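\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[lined,boxed,ruled]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}{\mathrm{st}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Solve}{\mathtt{Solve}}
\newcommand{\Route}{\mathtt{Route}}
\newcommand{\Sample}{\mathtt{Sample}}
\newcommand{\Scores}{\mathtt{Scores}}
\newcommand{\Invert}{\mathtt{Invert}}
\newcommand{\Main}{\mathtt{LinearSolver}}

\title{An Algorithm for Solving SDD Systems in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
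We give a randomized algorithm that solves a symmetric diagonally dominant (SDD) linear system with $m$ nonzero entries to relative error $\eps$ in expected time $O(m\log\eps^{-1})$. The best previous bound, due to Jambulapati and Sidford, is larger by a factor of $(\log\log n)^{O(1)}$. The algorithm computes approximate electrical flows in the same time, and its output is always correct. It runs an accelerated iteration on successive scalings of one spanning tree and replaces every matrix--vector product by a fresh random estimate. The tree and the sampling probabilities are found in linear time.
\end{abstract}

\section{Introduction}

A symmetric $n\times n$ matrix is \emph{diagonally dominant} (SDD) when each diagonal entry is at least the sum of the absolute values of the other entries in its row. Spielman and Teng~\cite{ST04} proved that a system in such a matrix with $m$ nonzero entries can be solved to relative error $\eps$ in time $O(m\log^c n\log\eps^{-1})$ for a constant $c$.\footnote{A vector $x$ solves a consistent system $Ax=b$ to relative error $\eps$ if $\|x-A^\dagger b\|_A\le\eps\|A^\dagger b\|_A$, where $\|y\|_A^2=y^TAy$.}

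Their theorem made SDD solvers a standard subroutine, for instance in algorithms for maximum flow~\cite{CKMST11} and sparsification~\cite{SS11}. Much of the later work on the solvers themselves has aimed at reducing the factor $\log^c n$. In this paper we remove it.

\subsection{Previous Nearly Linear Time Algorithms}

We omit the common factor $\log\eps^{-1}$ in this discussion. Koutis, Miller and Peng~\cite{KMP10,KMP11} brought the running time down to $m\log n$, up to powers of $\log\log n$. Kelner, Orecchia, Sidford and Zhu~\cite{KOSZ13} gave a much simpler solver, which repairs a flow along random cycles of a low-stretch tree and takes time $O(m\log^2 n\log\log n)$. Lee and Sidford~\cite{LS13} accelerated it and lowered the exponent of $\log n$ to $3/2$. Cohen et al.~\cite{CKM14} showed that a sampled preconditioner only has to be good in expectation, and obtained $O(m\log^{1/2}n\,(\log\log n)^{3+\delta})$ for every $\delta>0$.

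These algorithms measure the importance of an edge by its stretch over a tree, and some graphs force the average stretch to be $\Omega(\log n)$~\cite{AKPW95}. Jambulapati and Sidford~\cite{JS21} got past this barrier by adding a few edges to the tree. Their running time $O(m(\log\log n)^{O(1)})$ is the best we know of, and theirs is the work closest to ours.

Linear time was known in two restricted settings. It is achievable when $m\ge n\log^c n$ for a suitable constant $c$~\cite{KLP12}, and it is achievable for each right-hand side after $m\log^{O(1)}n$ preprocessing~\cite{KLPSS16}.

\subsection{Our Results}

We solve SDD systems in expected time $O(m\log\eps^{-1})$, including all preprocessing. For constant $\eps$ this is optimal, since the input has to be read. On a graph Laplacian the algorithm returns both voltages and an exactly feasible flow. They meet the two error bounds of the main theorem of~\cite{KOSZ13} with certainty, and only the running time is random. The precise statements are Theorem~\ref{thm:main} and Corollary~\ref{cor:sdd}. The constants in our analysis are very large, and we make no claim of practicality.

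\paragraph{Model of Computation.}
As in the main theorems of~\cite{KOSZ13,CKM14}, arithmetic on real numbers is exact and takes unit time. Let $U$ be the ratio of the largest edge weight to the smallest. A machine word has $O(\log(mU))$ bits. In unit time we may also read the binary exponent of a number, round a number to an integer that fits in a word, and draw a uniform random real. We assume $\log U\le m^{O(1)}$, which holds for every input of polynomial length and is used only to radix sort exponents. The main theorem of~\cite{JS21} is stated for $U\le m^{O(1)}$, where words have $O(\log m)$ bits. We do not analyze finite-precision arithmetic.

\subsection{Overview of our approach}

It is enough to solve $Lx=\chi$ for a graph Laplacian $L$. Take a spanning tree $T$, and let $A(\eta)$ be the Laplacian in which the tree weights are multiplied by $\eta$. An accelerated method reduces a system in $A(\eta)$ to about $\sqrt\kappa$ systems in $A(\kappa\eta)$. As $\eta$ grows the off-tree edges matter less, and a product with $A(\eta)$ can be estimated from a sample of them. If $m\eta^{-0.9}$ samples suffice, the total work at scale $\eta$ is at most about $\eta^{0.6}\cdot m\eta^{-0.9}$. For a large constant $\kappa$, the sum over $\eta=1,\kappa,\kappa^2,\dots$ is $O(m)$. Three things are needed to carry this out.

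\begin{itemize}
\item \textbf{Avoid inverting a sample.} A sample this small can fall far below the true matrix in a few directions, so an approximate solution for the sample may be poor for the true matrix. We draw a new sample for every product and measure all errors in the norms of the fixed matrices $A(\eta)$ (Sections~\ref{sec:alg}--\ref{sec:impl}).

\item \textbf{Find one tree that is good at every scale.} We construct a tree such that, for every $K$, identifying $O(m/K)$ of its vertices makes the average stretch $O(K^\gamma)$. Here $\gamma$ is a small constant and the bound does not involve $n$ (Section~\ref{sec:tree}).

\item \textbf{Estimate leverage scores in constant time per edge.} The tree controls effective resistances up to a correction of low rank. We measure the correction with random vectors, by calling the solver on much smaller graphs. Some of the estimates will be wrong, but a wrong estimate at scale $\eta$ has probability at most $e^{-\eta^2}$, which the iteration tolerates (Section~\ref{sec:scores}).
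\end{itemize}

Several ingredients come from earlier work. Scaling one tree throughout the recursion is from~\cite{KMP10,KMP11}, and it also appears in~\cite{KOSZ13}. Progress in expectation without oversampling is from~\cite{KOSZ13,CKM14}, and the use of leverage scores smaller than stretch is from~\cite{JS21}. The iteration is Polyak's heavy ball method~\cite{Pol64}. Our ball growing adapts~\cite{AKPW95}, and rooted forests of low stretch appear in~\cite{Mad10,CPW21}. Estimating resistances with random vectors is due to~\cite{SS11}, and estimating leverage scores from a uniform sample is due to~\cite{CLM15}. Filtering all edges through the minimum spanning forest of a sample is from~\cite{KKT95}.

\section{Preliminaries}\label{sec:prelim}

Let $G=(V,E,w)$ be a connected graph with $n$ vertices, $m$ edges, weights $w_e>0$ and resistances $r_e=1/w_e$. Parallel edges are allowed and loops are discarded. We fix a root $s\in V$ and hold its voltage at $0$, so voltages and demands are indexed by $V\setminus\{s\}$. For $e=(u,v)$ let $b_e=\mathbf 1_u-\mathbf 1_v$ and $L_e=w_eb_eb_e^T$. For $F\subseteq E$ let $L_F=\sum_{e\in F}L_e$. The Laplacian $L=L_E$ is then positive definite. Let $B$ have rows $b_e^T$, and let $R$ be the diagonal matrix of resistances.

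The effective resistance between $u$ and $v$ is $\|\mathbf 1_u-\mathbf 1_v\|_{L^{-1}}^2$. It is a metric, it does not increase when weights increase, and it is at most the total resistance of any path from $u$ to $v$.

\subsection{Electrical Flow}

A flow $f\in\mathbb R^E$ is \emph{feasible} for the demand $\chi$ if $B^Tf=\chi$. The least energy $\|f\|_R^2$ of a feasible flow is $\OPT=\|\chi\|_{L^{-1}}^2$. The dual energy of voltages $x$ is $\zeta(x)=2\chi^Tx-\|x\|_L^2=\OPT-\|x-L^{-1}\chi\|_L^2$. For feasible $f$, expanding the square gives
\begin{equation}\label{eq:gap}
\gap(f,x):=\|f-R^{-1}Bx\|_R^2=\|f\|_R^2-\zeta(x)=\big(\|f\|_R^2-\OPT\big)+\|x-L^{-1}\chi\|_L^2 .
\end{equation}

\subsection{Spanning Trees}

Let $T$ be a spanning tree rooted at $s$, and let $d_T$ be distance in $T$ with edge lengths $r_e$. For $X\subseteq V$, the distance after identifying the vertices of $X$ is
\[
d_{T/X}(u,v)=\min\{d_T(u,v),\ d_T(u,X)+d_T(v,X)\},
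\]
where $d_{T/\emptyset}=d_T$. We write $d_T(e)$ for the distance between the endpoints of $e$, and likewise for other distances. The total stretch $\st(T)=\sum_{e\notin T}w_ed_T(e)$ satisfies $L_{E\setminus T}\preceq\st(T)L_T$ by Cauchy--Schwarz. For $\eta\ge1$ and $e\notin T$, define the scaled Laplacian and the \emph{leverage score}
\[
A(\eta)=\eta L_T+L_{E\setminus T},\qquad \tau_e(\eta)=w_e\|b_e\|^2_{A(\eta)^{-1}}\le\min\{1,\ w_ed_T(e)/\eta\}.
\]
If $\eta\le\eta'$ then $A(\eta)\preceq A(\eta')\preceq(\eta'/\eta)A(\eta)$.

A vertex set $Y$ is \emph{closed} if it contains $s$ and the lowest common ancestor of any two of its members. The closure of $k$ vertices has at most $2k+1$ vertices. Each component of $T-Y$ is a subtree with at most one subtree removed, so it is adjacent to at most two vertices of $Y$. The \emph{compressed tree} $T_Y$ joins each vertex of $Y\setminus\{s\}$ to its nearest proper ancestor in $Y$, by an edge whose resistance is their distance in $T$.

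\begin{lemma}[Tree Compression]\label{lem:compress}
Let $Y$ be closed. Write voltages $x$ as the sum of a vector $x'$ that vanishes on $Y$ and the harmonic extension along $T$ of $x|_Y$. In the coordinates $(x',x|_Y)$, the form $L_T$ is block diagonal with blocks $L_T^\circ$ and $L_{T_Y}$, where $L_T^\circ$ is the submatrix of $L_T$ outside $Y$. If both endpoints of $e$ lie in $Y$, then $L_e$ is supported on the second block. In $O(n)$ time we can build $T_Y$, change coordinates for voltages or demands, and apply $(L_T^\circ)^{-1}$.
\end{lemma}
\begin{proof}
The extension is linear along the paths that form the edges of $T_Y$, and it is constant on the subtrees hanging from them or from $Y$. So its energy is $\|x|_Y\|_{L_{T_Y}}^2$. It is harmonic outside $Y$, hence $L_T$-orthogonal to $x'$. Each computation is a traversal of the tree.
\end{proof}

\subsection{Sampling and Standard Tools}

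A \emph{$p$-sample} of a set contains each element independently with probability $p$.

\begin{lemma}[Sampling]\label{lem:sample}
Let $S$ be a $p$-sample of a set $E'$, and let $\mathcal F$ be a fixed finite family of functions $E'\to[0,M]$. If $g\in\mathcal F$ is chosen in any way, possibly depending on $S$, then
\[
\E\sum_{e\in E'}g(e)\le\frac2p\Big(\E\sum_{e\in S}g(e)+M\ln|\mathcal F|\Big).
\]
\end{lemma}
\begin{proof}
Assume $M=1$, and let $\Delta(g)=\frac p2\sum_{E'}g(e)-\sum_Sg(e)$. For $y\in[0,1]$ we have $1-p+pe^{-y}\le e^{-py/2}$, so $\E e^{\Delta(g)}\le1$ for each fixed $g$. By Jensen's inequality, $\E\max_{\mathcal F}\Delta\le\ln\sum_{g\in\mathcal F}\E e^{\Delta(g)}\le\ln|\mathcal F|$.
\end{proof}

We apply this to families indexed by rooted forests that have at most $k$ given nodes and take their edges from $E$. For such a family, $\ln|\mathcal F|=O(k\log(2+m/k))$. We also use the following known results.
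\begin{itemize}\itemsep0pt
\item A minimum spanning forest can be found in expected linear time~\cite{KKT95}. Given a weighted forest and a list of pairs, the largest weight on the path joining each pair can be found in linear total time~\cite{Kin97}.
\item After linear preprocessing of a tree, lowest common ancestors and level ancestors take constant time~\cite{HT84,BV94}.
\item After linear preprocessing of a finite distribution, a draw takes constant time. A $p$-sample of $m$ elements can be drawn in expected time $O(1+pm)$~\cite{Dev86}.
\item If a linear straight-line program of size $k$, counting inputs and outputs, computes $y\mapsto Zy$, then running it backward computes $y\mapsto Z^Ty$ in time $O(k)$~\cite[Chapter 13]{BCS97}.
\end{itemize}

\section{A Linear Time SDD Solver}\label{sec:alg}

\subsection{An Iteration with Fresh Samples}

The solver relies on a procedure $\Scores(G)$, constructed in Sections~\ref{sec:tree} and~\ref{sec:scores}. It returns a spanning tree $T$ and a \emph{score} $\sigma_e\ge1$ for each off-tree edge. Let $\Sigma=\sum_{e\notin T}\sigma_e$. Fix a sufficiently large absolute constant $\kappa$, and set
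\[
\eta_j=\kappa^j,\quad A_j=A(\eta_j),\quad N=\lceil4\sqrt\kappa\ln\kappa\rceil\le\kappa^{0.6},\quad
\rho=\frac{\sqrt\kappa-1}{\sqrt\kappa+1},\quad\alpha=(1+\rho)^2,\quad\beta=\rho^2 .
\]
Note that $A_0=L$. Let $J\ge0$ be the least integer with $\eta_J\ge\kappa^2\st(T)$.

The procedure $\Sample_j$ draws $m_j=\lceil\kappa^8\eta_j^{-0.9}\Sigma\rceil$ off-tree edges independently, each equal to $e$ with probability $\sigma_e/\Sigma$. It returns
\begin{equation}\label{eq:sample}
\tilde A=\eta_jL_T+\sum_{e\notin T}(1+\xi_e)L_e=A_j+\sum_{e\notin T}\xi_eL_e ,
\end{equation}
where $1+\xi_e$ is the number of times $e$ was drawn, divided by its expectation. The flow \emph{induced} by $x$ in $\tilde A$ is $\eta_jw_eb_e^Tx$ on tree edges and $(1+\xi_e)w_eb_e^Tx$ on the others. It is feasible for the demand $\tilde Ax$.

Algorithm~\ref{alg:main} gives the solver. Every call uses new randomness, and $\Solve$ and $\Route$ use the tree and scores most recently computed for their graph.

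\begin{algorithm}[ht]
\DontPrintSemicolon
\SetKwProg{Fn}{Procedure}{}{}
\Fn{$\Solve_j(\chi)$}{
  \lIf{$j=J$}{\Return $(\eta_JL_T)^{-1}\chi$}
  $x_{-1}:=x_0:=0$\;
  \For{$k=0$ \KwTo $N-1$}{
    $\tilde A:=\Sample_j$;\quad
    $x_{k+1}:=x_k+\beta(x_k-x_{k-1})+\alpha\,\Solve_{j+1}(\chi-\tilde Ax_k)$\;
  }
  \Return $x_N$\;
}
\Fn{$\Route_j(\chi)$}{
  \lIf{$j=J$}{\Return the flow on $T$ that is feasible for $\chi$}
  $x:=\Solve_j(\chi)$;\quad $\tilde A:=\Sample_j$\;
  \Return (the flow induced by $x$ in $\tilde A$) $+\ \Route_{j+1}(\chi-\tilde Ax)$\;
}
\Fn{$\Invert(G,\chi,\eps)$}{
  $x:=0$\;
  \lFor{$\lceil\log_2\eps^{-1}\rceil$ rounds}{$(T,\sigma):=\Scores(G)$;\quad $x:=x+\Solve_0(\chi-Lx)$}
  \Return $x$\;
}
\Fn{$\Main(G,\chi,\eps)$}{
  \Repeat{$\gap(f,x)\le\eps\,\zeta(x)$}{
    $x:=\Invert(G,\chi,\eps/100)$\;
    $(T,\sigma):=\Scores(G)$;\quad $f:=R^{-1}Bx+\Route_0(\chi-Lx)$\;
  }
  \Return $(f,x)$\;
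}
\caption{$\Main$ and its subroutines}\label{alg:main}
\end{algorithm}

\subsection{Algorithm Guarantees}

\begin{theorem}[$\Main$]\label{thm:main}
For every $\eps\in(0,1/2]$, $\Main$ runs in expected time $O(m\log\eps^{-1})$. Its output always satisfies
\[
B^Tf=\chi,\qquad\|f\|_R^2\le(1+\eps)\OPT,\qquad\|x-L^{-1}\chi\|_L\le\sqrt\eps\,\|L^{-1}\chi\|_L .
\]
\end{theorem}

\begin{corollary}[SDD Systems]\label{cor:sdd}
A consistent SDD system whose matrix has no zero rows and $m$ nonzero entries, all integers of absolute value at most $U$, can be solved to relative error $\eps\in(0,1/2]$ in expected time $O(m\log\eps^{-1})$.
\end{corollary}
\begin{proof}
The reduction of~\cite[Appendix A]{KOSZ13} takes $O(m)$ time and produces a Laplacian system with $O(m)$ edges and weight ratio at most $2U$. A solution of that system with relative error $\eps$ yields one for the original system. If the graph is disconnected, identify one vertex from each component and make it the root. Now apply Theorem~\ref{thm:main} with accuracy $\eps^2$.
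\end{proof}

The property of the scores that we need is the following.

\begin{theorem}[$\Scores$]\label{thm:scores}
The output of $\Scores(G)$ satisfies $\E\,\Sigma=O(m)$ and $\E\,\st(T)=O(m^{1.001})$. For every $e\notin T$ and $\eta\ge1$,
\begin{equation}\label{eq:scores}
\Pr\big[\tau_e(\eta)>\sigma_e\eta^{-0.9}\ \big|\ T\big]\le e^{-\eta^2}.
\end{equation}
\end{theorem}

The proof of Theorem~\ref{thm:main} has four parts.
\begin{enumerate}\itemsep0pt
\item Under~\eqref{eq:scores}, each round of $\Invert$ halves the mean squared error (Section~\ref{sec:conv}).
\item Given the tree and the scores, $\Solve_0$ and $\Route_0$ take linear time (Section~\ref{sec:impl}).
\item Theorem~\ref{thm:scores} holds for $G$ if $\Invert$ is accurate on graphs with fewer edges (Sections~\ref{sec:tree} and~\ref{sec:scores}).
\item The resulting induction closes, and the recursive calls cost at most half of the total (Section~\ref{sec:time}).
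\end{enumerate}

\section{Convergence Rate Analysis}\label{sec:conv}

\begin{theorem}[Convergence]\label{thm:conv}
Suppose $(T,\sigma)$ satisfies~\eqref{eq:scores}, and let $\chi$ be fixed. Then $\Route_0(\chi)$ is feasible for $\chi$, and
\[
\E\|\Solve_0(\chi)-L^{-1}\chi\|_L^2\le\tfrac12\|\chi\|_{L^{-1}}^2,\qquad\E\|\Route_0(\chi)\|_R^2\le18\|\chi\|_{L^{-1}}^2 .
\]
The expectations are over both the scores and the samples.
\end{theorem}

Feasibility is immediate from the definition of $\Route$. For the two bounds we condition on $T$. We first analyze the procedures with an idealized noise, and then compare the actual noise with it.

\subsection{Ideal Noise}

In the \emph{ideal process}, the numbers $\xi_e$ in~\eqref{eq:sample} are independent and equal to $\pm\sqrt{\bar v_{e,j}}$ with equal probability, where
\[
\bar v_{e,j}=\kappa^{-8}\big/\max\{\tau_e(\eta_j),\ 1/\eta_j\}.
\]
For every fixed $x$ we then have
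\begin{equation}\label{eq:noise}
\E\|(\tilde A-A_j)x\|_{A_j^{-1}}^2=\sum_{e\notin T}\bar v_{e,j}\,\tau_e(\eta_j)\,w_e(b_e^Tx)^2\le\kappa^{-8}\|x\|_{A_j}^2 .
\end{equation}

\begin{lemma}[Ideal Voltages]\label{lem:idealsolve}
In the ideal process, $\E\|\Solve_j(\chi)-A_j^{-1}\chi\|_{A_j}^2\le\kappa^{-4}\|\chi\|_{A_j^{-1}}^2$ for all $j\le J$.
\end{lemma}
\begin{proof}
For $j=J$ this follows from $\eta_JL_T\preceq A_J\preceq(1+\kappa^{-2})\eta_JL_T$. Let $j<J$, assume the claim for $j+1$, and normalize $\|\chi\|_{A_j^{-1}}=1$. Put $y_k=x_k-A_j^{-1}\chi$ and $a_k=(\E\|y_k\|_{A_j}^2)^{1/2}$. Let $\chi_k=\chi-\tilde Ax_k$ and $P=(1+\beta)I-\alpha A_{j+1}^{-1}A_j$. Then
\[
y_{k+1}=Py_k-\beta y_{k-1}+n_k,\qquad
n_k=\alpha\big(\Solve_{j+1}(\chi_k)-A_{j+1}^{-1}\chi_k\big)+\alpha A_{j+1}^{-1}(A_j-\tilde A)x_k .
\]
The sample $\tilde A$ is independent of $x_k$, and the recursive call is independent of $\chi_k$. Using $A_j\preceq A_{j+1}$, $\alpha\le4$ and~\eqref{eq:noise}, we get
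\[
(\E\|n_k\|_{A_j}^2)^{1/2}\le4\kappa^{-2}\big(a_k+\kappa^{-4}(1+a_k)\big)+4\kappa^{-4}(1+a_k)\le5\kappa^{-2}a_k+8\kappa^{-4}.
\]

The operator $A_{j+1}^{-1}A_j$ is self-adjoint in the $A_j$ inner product, with spectrum in $[1/\kappa,1]$. So $P$ has spectrum in $[-2\rho,2\rho]$. Define $G_{-1}=0$, $G_0=I$ and $G_{k+1}=PG_k-\beta G_{k-1}$. Then $\rho^{-k}G_k$ is the $k$th Chebyshev polynomial of the second kind in $P/(2\rho)$, so $G_k$ has norm at most $(k+1)\rho^k$. Since $y_k=(G_k-\beta G_{k-1})y_0+\sum_{l<k}G_{k-l-1}n_l$,
\[
a_k\le(2k+1)\rho^k+\sum_{l<k}(k-l)\rho^{k-l-1}\big(5\kappa^{-2}a_l+8\kappa^{-4}\big).
\]
Let $\mu=1-\kappa^{-1/2}$, so that $\sum_{d\ge1}d\rho^{d-1}\mu^{-d}=(\sqrt\kappa+1)^2/\mu\le2\kappa$. We claim $a_k\le8\kappa\mu^k+32\kappa^{-3}$. If this holds for all $l<k$, the last display gives $a_k\le4\kappa\mu^k+80\mu^k+320\kappa^{-4}+16\kappa^{-3}$, which proves it for $k$. Finally $\mu^N\le\kappa^{-4}$, so $a_N\le40\kappa^{-3}\le\kappa^{-2}$.
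\end{proof}

\begin{lemma}[Ideal Flow]\label{lem:idealroute}
In the ideal process, $\E\|\Route_0(\chi)\|_R^2\le9\|\chi\|_{L^{-1}}^2$.
\end{lemma}
\begin{proof}
Let $\chi_j$ be the demand passed to $\Route_j$, and let $a_j^2=\E\|\chi_j\|_{A_j^{-1}}^2$. Lemma~\ref{lem:idealsolve} and~\eqref{eq:noise} give $a_{j+1}\le(\kappa^{-2}+2\kappa^{-4})a_j\le2\kappa^{-2}a_j$. Since $\E(1+\xi_e)^2\le2\eta_j$, the flow added at level $j<J$ has expected energy at most $2\eta_j\E\|x\|_{A_j}^2\le4\eta_ja_j^2$. The flow at level $J$ has energy $\|\chi_J\|^2_{L_T^{-1}}\le2\eta_J\|\chi_J\|^2_{A_J^{-1}}$. So the root mean square norm of the total flow is at most $\sum_j2\kappa^{j/2}(2\kappa^{-2})^ja_0\le3a_0$.
\end{proof}

\subsection{Actual Noise}

The same scores serve for all samples, so their errors are correlated with the iterates. The next lemma shows that this costs at most a factor of two. Together with the two lemmas above it proves Theorem~\ref{thm:conv}.

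\begin{lemma}[Comparison]\label{lem:compare}
Let $y$ be $\Solve_0(\chi)-L^{-1}\chi$ with the norm $\|\cdot\|_L$, or $\Route_0(\chi)$ with the norm $\|\cdot\|_R$. Under~\eqref{eq:scores}, $\E\|y\|^2$ is at most twice its value in the ideal process.
\end{lemma}
\begin{proof}
Number the calls to $\Sample$ by $k=1,\dots,Q$. Let call $k$ have level $j(k)$ and noise vector $\xi^{(k)}$. At most $2N^{j+1}$ calls have level $j$. Each $\xi^{(k)}$ multiplies a vector that does not depend on it, and all later steps are linear. So $y$ is affine in each $\xi^{(k)}$ separately:
\[
y=\sum_{\mathbf e}c_{\mathbf e}\prod_{k=1}^Q\xi^{(k)}_{e_k},\qquad\mathbf e\in\big((E\setminus T)\cup\{\ast\}\big)^Q,\qquad\xi^{(k)}_\ast=1 .
\]
The vectors $c_{\mathbf e}$ depend only on $T$ and $\chi$. They do not depend on the scores.

Given the scores, the $\xi^{(k)}$ are independent with mean zero. At level $j$ the covariance matrix is at most the diagonal matrix with entries $v_{e,j}=\Sigma/(m_j\sigma_e)\le\kappa^{-8}\eta_j^{0.9}/\sigma_e$. Tensor products preserve the order on positive semidefinite matrices. Hence, with $v_{\ast,j}=\bar v_{\ast,j}=1$,
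\[
\E\big[\|y\|^2\mid\sigma\big]\le\sum_{\mathbf e}\|c_{\mathbf e}\|^2\prod_kv_{e_k,j(k)} .
\]
In the ideal process, $\E\|y\|^2$ equals the same sum with $\bar v$ in place of $v$. Put $\theta_{e,j}=v_{e,j}/\bar v_{e,j}$. It is enough to show that $\E\prod_k\theta_{e_k,j(k)}\le2$ for every $\mathbf e$.

We always have $\theta_{e,j}\le\eta_j$. By~\eqref{eq:scores}, $\theta_{e,j}>1$ has probability at most $e^{-\eta_j^2}$. Suppose some factor exceeds $1$, and let $j\ge1$ be the largest level of such a factor. At most $4N^{j+1}\le4\eta_j^{1.2}$ factors have level at most $j$, and each of them is at most $\eta_j$. A union bound gives
\[
\E\prod_k\theta_{e_k,j(k)}\le1+\sum_{j\ge1}2\eta_j^{1.2}\,e^{-\eta_j^2}\exp\big(4\eta_j^{1.2}\ln\eta_j\big)\le2
\]
for large $\kappa$.
\end{proof}

\section{Implementing the Recursion}\label{sec:impl}

A call deep in the recursion cannot afford to touch all of $T$. It only needs the part of the tree that connects its samples.

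\begin{lemma}[Implementation]\label{lem:impl}
Given $T$ and the scores, $\Solve_0$ and $\Route_0$ take time $O(m+\Sigma+\st(T)^{0.7})$. Once the samples are fixed, $\Solve_0$ is a linear straight-line program of this size.
\end{lemma}
\begin{proof}
The samples do not depend on the demand, so we draw them all in advance. Consider a call at level $j$ that, together with its descendants, uses $q$ sampled edges. Let $Y$ be the closure of their endpoints. The call forms linear combinations, multiplies by $L_T$ and by $L_e$ for these edges, and applies $L_T^{-1}$. By Lemma~\ref{lem:compress}, these operations act separately on the two blocks.

On the block of $Y$, the call is the same procedure run on $T_Y$. On the other block the sampled terms vanish, so $\Solve_j$ acts as $\nu_j(L_T^\circ)^{-1}$ for a scalar $\nu_j$. This scalar is the output of the procedure on the one-dimensional instance with $L_T=\chi=1$ and no off-tree edges, and it is computed from $\nu_{j+1}$ in constant time. The flow that $\Route$ places on off-tree edges depends only on the block of $Y$. We compute just that part, and at the end we recover the flow on $T$ from feasibility.

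Thus each call compresses the tree it receives to $O(1+q)$ vertices and passes the result to its $O(1)$ children. If we charge each compression to the parent, a call costs $O(1+q)$. An edge sampled at level $j$ is counted by at most $j+2$ calls. Since $N\le\kappa^{0.6}$, the total time is
\[
O\Big(m+\sum_{j<J}(j+2)N^{j+1}m_j\Big)=O\Big(m+\sum_{j<J}(j+2)\big(\kappa^{-0.3j}\Sigma+\kappa^{0.6j}\big)\Big)=O\big(m+\Sigma+\st(T)^{0.7}\big).\qedhere
\]
\end{proof}

\section{Trees of Low Rooted Stretch}\label{sec:tree}

\begin{theorem}[Rooted Stretch]\label{thm:tree}
Fix $\gamma\in(0,1)$. We can compute a spanning tree $T$ and sets $X(K)\subseteq V$ for $K\ge1$, which shrink as $K$ grows, such that
\[
|X(K)|\le2m/K\qquad\text{and}\qquad\E\sum_{e\in E}w_e\,d_{T/X(K)}(e)=O(mK^\gamma).
\]
The expected time is $O(m)$, apart from $O(\log m)$ sorts of exponents, on lists of expected total length $O(m)$.
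\end{theorem}

We build $T$ in stages. Each stage reduces the number of trees in a rooted forest. The later stages look at only a sample of the edges.

\subsection{One Stage}

In a rooted forest with edge lengths, let $\dist(a,b)$ be the distance between $a$ and $b$ if they lie in the same tree. Otherwise let it be the sum of their distances to their roots.

\begin{lemma}[One Stage]\label{lem:stage}
Fix $\gamma\in(0,1)$, and let $\lambda$ be large enough in terms of $\gamma$. Let $\Gamma$ be a connected graph with at most $\bar n$ nodes and $\bar m\le\bar n\lambda^{1/\gamma}$ edges, with lengths $\ell_e>0$ and costs $\omega_e\ge0$. With one sort and expected time $O((\bar n+\bar m)\log\lambda)$, we can find a rooted spanning forest with at most $\max\{1,\bar n/\lambda\}$ trees such that:
\begin{enumerate}\itemsep0pt
\item[(a)] $\sum_e\omega_e\dist(e)/\ell_e\le\lambda^\gamma\sum_e\omega_e$;
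\item[(b)] if $a$ and $b$ are joined by a path whose edges have length at most $\theta$, then $\dist(a,b)\le\lambda^{1+\gamma}\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $q=\lceil4/\gamma\rceil$, $y=(24\lambda)^{1/q}$ and $h=\lceil y\ln^2\lambda\rceil$. Let $z$ be the least power of two that is at least $4h+1$, so $z\le y\ln^3\lambda$. Let $\Psi$ be a minimum spanning tree of $\Gamma$ under $\ell$. Scale the costs to have sum $\bar n$, unless they are all zero. Then add $\bar n/\bar m$ to every cost and a further $1$ to the costs in $\Psi$. The total is at most $3\bar n$.

\emph{Construction.} We maintain a forest whose trees we call clusters, starting from single nodes. To \emph{ground} a cluster is to choose one of its nodes as a root. Two nodes are \emph{settled} if they lie in the same cluster or both lie in grounded clusters. This is an equivalence relation. We proceed in rounds $k$ in increasing order. An edge $e$ is \emph{active} from round $k(e)=\lceil\log_z\ell_e\rceil$ until its endpoints are settled. Rounds with no active edge are skipped.

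In a round, form the graph of active edges on the clusters, with all grounded clusters merged into one vertex. Repeatedly grow a breadth-first ball and remove it, until no edge remains. Start from the merged vertex if it has an edge, and after that from any vertex that still has one. Let $\mathrm{in}(d)$ be the cost of the edges inside the ball of radius $d$. Stop at the first $d\ge1$ for which the edges leaving the ball cost at most $\mathrm{in}(d)/(2y)$. Then do the following.
\begin{itemize}\itemsep0pt
\item If $d>h$, ground each ungrounded cluster at depth at most $d-h$.
\item Join every other cluster of positive depth to its parent, using its breadth-first edge.
\item Call the edges leaving the ball \emph{cut}, and multiply their costs by $y$.
\end{itemize}
Every edge inside the ball is now settled. At the end of the round, ground each ungrounded cluster that has at least $4\lambda$ nodes or meets an edge of $\Psi$ that has been cut $q$ times. When no rounds remain, all nodes are settled with each other. So either every cluster is grounded, or there is a single cluster, which we root anywhere.

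\emph{Costs.} The edges that survive a round have at most half of the cost that was active in it, even after the multiplication by $y$. So the active cost, summed over all rounds, is at most $6\bar n$. Let $a(e)$ be the number of times $e$ is cut. The final costs, which are the initial ones multiplied by $y^{a(e)}$, also sum to at most $6\bar n$.

\emph{Roots.} In a ball with $d>h$, the stopping rule gives
\[
\mathrm{in}(d-h)\le\big(1+\tfrac1{2y}\big)^{-h}\mathrm{in}(d)\le e^{-(\ln\lambda)^2/4}\,\mathrm{in}(d).
\]
Every edge costs at least $\bar n/\bar m$, so this ball grounds at most $2\,\mathrm{in}(d-h)\,\bar m/\bar n$ clusters. All balls together ground at most $12\bar me^{-(\ln\lambda)^2/4}\le\bar n/(4\lambda)$ clusters. At most $6\bar n/y^q=\bar n/(4\lambda)$ edges of $\Psi$ are cut $q$ times, and each grounds at most two clusters. At most $\bar n/(4\lambda)$ clusters are grounded because of their size. The total is at most $\bar n/\lambda$.

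\emph{Distances.} After round $k$, an ungrounded cluster has diameter at most $z^{k+1}$, and a node of a grounded cluster is within $z^{k+1}$ of its root. Indeed, each new path in question crosses at most $2h+1$ old clusters and $2h$ new edges, and each of these contributes at most $z^k$. Clusters are never split and roots never change. So nodes settled by the end of round $k$ have $\dist\le2z^{k+1}$ in the final forest.

An edge $e\in\Psi$ is settled by the end of round $k(e)+q-1$. If $a$ and $b$ are as in (b), their path in $\Psi$ also has edges of length at most $\theta$. They are therefore settled by the end of round $\lceil\log_z\theta\rceil+q-1$, and $\dist(a,b)\le2z^{q+1}\theta\le\lambda^{1+\gamma}\theta$. The same argument shows that every edge is active in at most $q$ rounds, so $a(e)\le q$.

Each edge is settled by the end of round $k(e)+a(e)$. Hence $\dist(e)/\ell_e\le2z^{a(e)+2}\le2z^2(z/y)^qy^{a(e)}$. The bound on the final costs now gives (a), with the factor $12z^2(z/y)^q\le\lambda^\gamma$.

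\emph{Time.} We sort the edges by $k(e)$. A round is linear in its number of active edges, apart from maintaining cluster labels. We merge ungrounded clusters by relabeling the smaller ones, and we flag each node once when its cluster is grounded. Ungrounded clusters start each round with fewer than $4\lambda$ nodes, so a node is relabeled $O(\log\lambda)$ times.
\end{proof}

\subsection{All Stages}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
We prove the theorem with exponent $10\gamma$, which suffices. Let $\lambda_0$ be a large constant, and define
\[
K_0=1,\qquad\lambda_j=\lambda_0K_j^\gamma,\qquad K_{j+1}=\lambda_jK_j,\qquad p_j=K_j^{-\gamma},\qquad\bar n_j=2m/K_j .
\]
Before stage $j$ we have a rooted spanning forest $F_j$ of $G$ with root set $X_j$, and lengths $\ell_j(e)$. Initially $F_0$ is empty, $X_0=V$ and $\ell_0=r$. We stop when $F_j$ is a single tree $T$, and we leave everything unchanged in later stages. Until then $|X_j|\le\bar n_j$.

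In stage $j$, contract each tree of $F_j$ to its root. Let $\Psi_j$ be a minimum spanning tree of the contracted graph under the original resistances. For $j\ge1$ it can be found among the edges of $\Psi_{j-1}$. Let $S$ be a $p_j$-sample of $E$. Apply Lemma~\ref{lem:stage}, with $\bar n_j$ and $\lambda_j$, to the non-loop edges of $S\cup\Psi_j$. Use the lengths $\ell_j$, and use cost $w_e\ell_j(e)$ on $S$ and cost $0$ elsewhere. The lemma applies because $m\le\bar n_j\lambda_j^{1/\gamma}$.

Add the resulting forest to $F_j$ to obtain $F_{j+1}$, and let $X_{j+1}$ be its roots. For \emph{every} edge $e$ define $\ell_{j+1}(e)=\ell_j(e)+\dist_j(e)$. Here $\dist_j(e)$ is the value of $\dist$ in the new forest between the two nodes that contain the endpoints of $e$. These lengths are not stored. For a non-loop edge we can compute $\ell_j(e)$ in $O(j+1)$ time from the depths recorded in earlier stages.

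\emph{The lengths bound the rooted distances.} If the endpoints of $e$ lie in different trees of $F_j$, then $\ell_j(e)$ is at least $r_e$ plus their distances to their roots. Otherwise $\ell_j(e)$ is at least their distance in $F_j$. Both claims follow by induction, since a path in the contracted graph expands to a walk between the same roots whose resistance is at most the $\ell_j$-length of the path. Hence $d_{T/X_j}(e)\le\ell_j(e)$.

\emph{Worst case.} We claim $w_e\ell_j(e)\le K_j^{1+2\gamma}$ for all $e$. The endpoints of $e$ are joined in $\Psi_j$ by edges of resistance at most $r_e$. By induction these edges have length at most $K_j^{1+2\gamma}r_e$. Lemma~\ref{lem:stage}(b) then gives $w_e\ell_{j+1}(e)\le(1+\lambda_j^{1+\gamma})K_j^{1+2\gamma}\le K_{j+1}^{1+2\gamma}$.

\emph{Average.} Let $\Theta_j=\sum_ew_e\ell_j(e)$, and condition on the stages before $j$. Each rooted spanning forest of the contracted graph defines a function $e\mapsto\min\{w_e\dist(e),K_{j+1}^{1+2\gamma}\}$. For the forest we construct, the minimum is always the first term. By Lemma~\ref{lem:stage}(a), the sum of this function over $S$ has expectation at most $\lambda_j^\gamma p_j\Theta_j$. Lemma~\ref{lem:sample} gives
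\[
\E\,\Theta_{j+1}\le(1+2\lambda_j^\gamma)\,\E\,\Theta_j+O\big(K_{j+1}^{1+2\gamma}\,\bar n_j\,p_j^{-1}\log(2+K_j)\big)
\le\tfrac12\lambda_j^{5\gamma}\,\E\,\Theta_j+O(mK_{j+1}^{5\gamma}).
\]
The last step uses $K_{j+1}\bar n_j/p_j=2\lambda_0mK_j^{2\gamma}$. Since $\Theta_0=m$, induction gives $\E\,\Theta_j=O(mK_j^{5\gamma})$.

Given $K$, take the least $j$ with $K_j\ge K$, so that $K_j\le\lambda_0K^2$. Let $X(K)=X_j$ if $|X_j|\ge2$, and let $X(K)=\emptyset$ otherwise. Both bounds follow. The expected time is $O\big(\sum_j(p_jm+\bar n_j)(j+\log\lambda_j)\big)=O(m)$, because $K_j$ grows at least geometrically.
\end{proof}

\section{Computing the Scores}\label{sec:scores}

In this section we define $\Scores(G)$ and prove Theorem~\ref{thm:scores}. We assume inductively that, on every graph with fewer than $m$ edges,
\begin{equation}\label{eq:invert}
\E\|\Invert(G,\chi,\eps)-L^{-1}\chi\|_L^2\le\eps\|\chi\|_{L^{-1}}^2\qquad\text{for all }\chi\text{ and }\eps\in(0,1).
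\end{equation}

We first apply Theorem~\ref{thm:tree} with $\gamma=10^{-4}$. Taking $K=3m$ shows that $\E\,\st(T)=O(m^{1.001})$. Let $t_0$ be a sufficiently large constant integer, and let $t_{i+1}=t_i^4$. \emph{Level} $i\ge1$ will be responsible for the scales $\eta\in(t_{i-1},t_i]$. Constants in bounds that mention $t_i$ do not depend on $t_0$.

\subsection{Rounding Edges to Terminals}

List the vertices in a depth-first preorder of $T$, repeating each as many times as its degree in $G$. Let $Y_0=V$. For $i\ge1$, let $Y_i$ be the closure of $X(t_i^8)$ together with the vertices at positions divisible by $t_i^8$. These sets are nested, and $|Y_i|\le1+8m/t_i^8$. Let $i^*$ be the least $i\ge1$ with $t_i^8>2m$. Then $Y_{i^*}=\{s\}$, and $|Y_i|\le10m/t_i^8$ for $1\le i<i^*$. A component of $T-Y_i$ occupies at most two intervals of the list, so its total degree is less than $2t_i^8$.

View $T$ as a union of segments of lengths $r_e$. For each edge of $T_{Y_i}$, cut the corresponding path of $T$ at a uniformly random point. Each resulting piece contains exactly one vertex of $Y_i$. Let $c_i(a)$ be that vertex for the piece containing $a$. The cuts at different levels are independent.

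For a vertex $u$, put $u_0=u$ and $u_i=c_i(u_{i-1})$. For an off-tree edge $e=(u,v)$, define
\[
\delta_i(e)=\begin{cases}d_T(u_{i-1},v_{i-1})&\text{if }u_i=v_i,\\ d_T(u_{i-1},u_i)+d_T(v_{i-1},v_i)&\text{otherwise,}\end{cases}
\qquad\Lambda_i(e)=\sum_{l=1}^i\delta_l(e).
\]
For $i>i^*$ we have $u_i=v_i=s$ and $\delta_i(e)=0$.

\begin{lemma}[Rounding]\label{lem:round}
For every $i\ge1$ the following hold.
\begin{enumerate}\itemsep0pt
\item[(a)] If $u_i=v_i$, then $d_T(e)\le\Lambda_i(e)$. Otherwise $d_T(u,u_i)+d_T(v,v_i)\le\Lambda_i(e)$ and $d_{T/Y_{i+1}}(u_i,v_i)\le\Lambda_{i+1}(e)$.
\item[(b)] Each tree edge lies on the path from $u$ to $u_i$ for fewer than $2t_i^8$ pairs of an edge $e$ and an endpoint $u$ of $e$.
\item[(c)] $\E\sum_{e\notin T}w_e\Lambda_i(e)=O(mt_i^{0.001})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the triangle inequality. For (b), note that $u_i=u$ when $u\in Y_i$. Otherwise $u_i$ is adjacent to the component of $T-Y_i$ that contains $u$. Each tree edge meets at most one such component, and the component has total degree less than $2t_i^8$.

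For (c), fix $T$ and the earlier levels, and let $a=u_{i-1}$ and $b=v_{i-1}$. We first show that $\E\,\delta_i(e)\le2d_{T/Y_i}(a,b)$. A point at distances $x$ and $\ell-x$ from the ends of a cut path is moved an expected distance $2x(\ell-x)/\ell\le2\min\{x,\ell-x\}$. So $\E\,d_T(a,c_i(a))\le2d_T(a,Y_i)$, and therefore $\E\,\delta_i(e)\le2d_T(a,Y_i)+2d_T(b,Y_i)$. If the path from $a$ to $b$ meets $Y_i$, this is the claim.

Otherwise $a$ and $b$ lie in one component of $T-Y_i$, which contains at most one cut path, say of length $\ell$. They are separated with probability at most $d_T(a,b)/\ell$, and in that case $\delta_i(e)\le d_T(a,b)+\ell$. So we also have $\E\,\delta_i(e)\le2d_T(a,b)$, and the claim follows.

If $a\ne b$, then $d_{T/Y_i}(a,b)\le d_{T/Y_i}(e)+\Lambda_{i-1}(e)$ by (a). Thus $\E\Lambda_i(e)\le3\E\Lambda_{i-1}(e)+2d_{T/Y_i}(e)$. The distance $d_{T/Y_i}(e)$ is nondecreasing in $i$, so $\E\Lambda_i(e)\le(3^i-1)d_{T/Y_i}(e)$. Now apply Theorem~\ref{thm:tree} with $K=t_i^8$, and use $3^i\le\log_2t_i$.
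\end{proof}

We summarize all levels in the single number
\[
\pi_e=1+w_e\sum_{i\ge1}t_i^{-1/200}\delta_i(e).
\]
Then $w_e\Lambda_i(e)\le\pi_et_i^{1/200}$ for all $i$, and $\E\sum_e\pi_e=O(m)$ by Lemma~\ref{lem:round}(c).

All of this takes $O(m)$ time. The set $Y_i$ and the restriction of $c_i$ to $Y_{i-1}$ are computed on $T_{Y_{i-1}}$. The pairs $(i,a)$ with $a\in Y_i$ and $i\le i^*$ form a tree of size $O(m)$, in which the parent of $(i-1,a)$ is $(i,c_i(a))$. Prefix sums and ancestor queries in this tree and in $T$ give each $\pi_e$ in constant time.

\subsection{Test Vectors}

For $1\le i<i^*$, let $S_i$ be independent $t_i^{-5}$-samples of $E\setminus T$. Let $Q_i$ be the closure of $Y_i$ together with the endpoints of all edges in $S_i\cup S_{i+1}\cup\cdots$.

Fix a level $i<i^*$ and write $t=t_i$. Let $H$ be the graph on $Q_i$ with Laplacian $L_H=tL_{T_{Q_i}}+L_{S_i}$. Its expected number of edges is $O(mt^{-5})$. If it has more than $m/t$ edges, we say that level $i$ \emph{overflows}, and we run no tests. This has probability $O(t^{-4})$.

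Otherwise, let $H'$ be $H$ with all of $Y_{i+1}$ identified with the root. We extend voltages on $H'$ by zero to $Q_i$. A \emph{test vector} is
\[
\phi=(Z-Z')^TC^Tg .
\]
Here $Z$ and $Z'$ are the linear maps computed by $\Invert$ on $H$ and $H'$ with accuracy $t^{-32}$. The matrix $C$ is the weighted incidence matrix of $H$, so that $C^TC=L_H$, and $g$ is a vector of independent random signs. We generate $t^3$ test vectors, each with its own $Z$, $Z'$ and $g$.

\begin{lemma}[Tests]\label{lem:test}
Condition on $H$, and suppose that level $i$ does not overflow. A test vector $\phi$ has the following properties.
\begin{enumerate}\itemsep0pt
\item[(a)] $\E\|\phi\|_{L_H}^2=O(mt^{-32})$.
\item[(b)] Let $a,b\in Q_i$ have effective resistance $\mathcal R$ in $H$, and suppose $\mathcal R>2d_{T/Y_{i+1}}(a,b)/t$. Then $|\phi(a)-\phi(b)|\ge0.3\sqrt{\mathcal R}$ with probability at least $3/32$.
\end{enumerate}
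\end{lemma}
\begin{proof}
Let $\Pi=L_H^{-1}-L_{H'}^{-1}$, with the second inverse padded by zeros. Then $\Pi L_H\Pi=\Pi$ and $\Tr(L_H\Pi)=|Y_{i+1}|-1\le8mt^{-32}$. Since $L_{H'}^{-1}\preceq L_H^{-1}$, assumption~\eqref{eq:invert} gives, for every $y$,
\begin{equation}\label{eq:testerr}
\E\|(Z-Z'-\Pi)y\|_{L_H}^2\le4t^{-32}\|y\|_{L_H^{-1}}^2 .
\end{equation}
The Frobenius norm is unchanged by transposition, so $\E\|\phi\|_{L_H}^2=\E\|C(Z-Z')C^T\|_F^2$. Apply~\eqref{eq:testerr} to each column of $C^T$. This bounds the last quantity by $2\Tr(L_H\Pi)+8t^{-32}|Q_i|$, which proves (a).

For (b), let $y=\mathbf 1_a-\mathbf 1_b$. The effective resistance between $a$ and $b$ in $H'$ is at most $d_{T/Y_{i+1}}(a,b)/t<\mathcal R/2$. Hence $\|\Pi y\|_{L_H}^2=y^T\Pi y\ge\mathcal R/2$. By~\eqref{eq:testerr} and Markov's inequality, the vector $y'=C(Z-Z')y$ has length at least $0.6\sqrt{\mathcal R}$ with probability at least $1/2$. Now $\phi(a)-\phi(b)=g^Ty'$, and $\E_g(g^Ty')^4\le3\|y'\|^4$. By the Paley--Zygmund inequality, $|g^Ty'|\ge\|y'\|/2$ with probability at least $3/16$.
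\end{proof}

\subsection{Accepting Edges}

We cannot afford to evaluate the test vectors on all edges. We evaluate them on the sample and extend the outcome by transitivity.

For $e\notin T$, let $\Delta_e$ be the largest power of two that is at most $\sqrt{r_e/t}$. For each test vector, choose a shift $\varsigma$ uniformly from $[0,\max_e\Delta_e)$. The \emph{cells} of $e$ are the intervals $[\varsigma+k\Delta_e,\varsigma+(k+1)\Delta_e)$ for integers $k$. If $r_{e'}\le r_e$, then each cell of $e'$ lies in a cell of $e$.

We define acceptance from the top level down. At levels $i\ge i^*$ every edge is accepted. For $i<i^*$, regard each off-tree edge $(u,v)$ as joining $u_i$ and $v_i$.
\begin{itemize}
\item An edge $e\in S_i$ is \emph{good} if it is accepted at level $i+1$ and, for every test vector $\phi$ of level $i$, the values $\phi(u_i)$ and $\phi(v_i)$ lie in the same cell of $e$. If the level overflows, no edge is good.\footnote{To keep the rounded numbers within a word, we also declare $e$ not good if one of these values exceeds $(mU)^{10}\Delta_e$ in absolute value, where $U$ is the weight ratio of the current graph. We have $\phi(a)^2/\Delta_e^2\le4m^2U\|\phi\|_{L_H}^2$, so by Markov's inequality this affects $O(m^{-10})$ edges in expectation. That is negligible in Lemma~\ref{lem:reject}.}
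\item Let $\Phi_i$ be a minimum spanning forest of the good edges on the node set $Y_i$, under the resistances $r$.
\item An off-tree edge $e$ is \emph{accepted} at level $i$ if $u_i$ and $v_i$ are joined in $\Phi_i$ by a path, possibly empty, whose edges have resistance at most $r_e$.
\end{itemize}

Every good edge is accepted. If $e$ is accepted at level $i$, then it is accepted at level $i+1$, since we can concatenate the paths that accept the edges of its path. Moreover, the cells are nested, so
\begin{equation}\label{eq:accepted}
|\phi(u_i)-\phi(v_i)|\le\sqrt{r_e/t_i}\qquad\text{for every test vector $\phi$ of level $i$.}
\end{equation}
Let $D_i$ be the set of off-tree edges not accepted at level $i$, and let $D_0=E\setminus T$. These sets shrink as $i$ grows.

\begin{lemma}[Few Rejections]\label{lem:reject}
For every $i\ge1$, we have $\E|D_i|\le mt_i^{-2}$.
\end{lemma}
\begin{proof}
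We use downward induction, starting from $D_{i^*}=\emptyset$. Let $i<i^*$, $t=t_i$ and $p=t^{-5}$. Suppose the level does not overflow. We sort the edges of $S_i$ that are not good into three kinds.

The first kind are those in $D_{i+1}$. The sample $S_i$ is independent of $D_{i+1}$, so their expected number is at most $p\,\E|D_{i+1}|$. The second kind are those with $w_e\Lambda_i(e)>t^3$. By Lemma~\ref{lem:round}(c), their expected number is $O(pmt^{-2.99})$.

The third kind are the rest, which are separated by the cells of some test vector. Let $S'$ consist of the edges of $S_i$ with $u_i\ne v_i$ and $w_e\Lambda_i(e)\le t^3$. Extend a test vector $\phi$ harmonically along $T$ to all of $V$, so that $\|\phi\|_{L_H}^2=t\|\phi\|_{L_T}^2+\|\phi\|_{L_{S_i}}^2$. By Cauchy--Schwarz, $(\phi(u)-\phi(u_i))^2$ is at most $d_T(u,u_i)$ times the energy of $\phi$ on the tree path from $u$ to $u_i$. Parts (a) and (b) of Lemma~\ref{lem:round} therefore give
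\[
\sum_{e\in S'}w_e\big(\phi(u_i)-\phi(v_i)\big)^2\le3\|\phi\|_{L_{S_i}}^2+3\cdot t^3\cdot2t^8\,\|\phi\|_{L_T}^2\le6t^{11}\|\phi\|_{L_H}^2 .
\]
By Lemma~\ref{lem:test}(a), the right side has expectation $O(mt^{-21})$. The shift separates $\phi(u_i)$ from $\phi(v_i)$ with probability at most $2\sqrt{tw_e}\,|\phi(u_i)-\phi(v_i)|$. Sum over $S'$ and over the $t^3$ tests, and apply Cauchy--Schwarz. The expected number of edges of the third kind is
\[
O\big(t^{3.5}\sqrt{pm}\,\sqrt{mt^{-21}}\big)=O(pmt^{-4.5}).
\]

Now condition on $T$, the sets $Y_l$ and the maps $c_l$. Each forest on $Y_i$ formed from off-tree edges determines the indicator function of the edges it would fail to accept. Let $\mathcal F$ consist of these functions and the zero function. Then $\ln|\mathcal F|=O(mt^{-8}\log t)$. Apply Lemma~\ref{lem:sample} to the indicator of $D_i$, replaced by zero in case of overflow. An edge of $S_i\cap D_i$ is not good, and overflow adds $O(mt^{-4})$ to the expectation. So
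\[
\E|D_i|\le2\,\E|D_{i+1}|+O\big(mt^{-2.99}+mt^{-4.5}+mt^{-3}\log t+mt^{-4}\big)\le mt^{-2}
\]
when $t_0$ is large.
\end{proof}

\subsection{The Scores}

Let $i(e)\ge1$ be the first level at which $e$ is accepted. The procedure $\Scores$ returns $T$ and
\[
\sigma_e=15\pi_e+t_{i(e)-1}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:scores}, assuming~\eqref{eq:invert} for smaller graphs]
By Lemma~\ref{lem:reject},
\[
\E\,\Sigma\le15\,\E\sum_e\pi_e+mt_0+\sum_{i\ge1}t_i\,\E|D_i|=O(m).
\]

It remains to prove~\eqref{eq:scores}. Fix $e=(u,v)$ and $\eta$. If $\eta\le t_{i(e)-1}$, then $\tau_e(\eta)\le1\le\sigma_e\eta^{-0.9}$. So we may suppose that $t_{i-1}<\eta\le t_i=t$ and that $e$ is accepted at level $i$. We have
\[
w_e\Lambda_{i+1}(e)\le\pi_et_{i+1}^{1/200}\le\pi_e\eta^{0.08}.
\]
If $u_i=v_i$, then $\tau_e(\eta)\le w_ed_T(e)/\eta\le\pi_e\eta^{-0.92}$ by Lemma~\ref{lem:round}(a), and we are done. Otherwise $i<i^*$ and the level does not overflow. Let $\mathcal R$ be the effective resistance between $u_i$ and $v_i$ in $H$.

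First suppose that $\mathcal R\le\max\{2\Lambda_{i+1}(e),12r_e\}/t$. The graph $H$ is a compression of a subgraph of the graph of $A(t)$. So the effective resistance between $u_i$ and $v_i$ in $A(t)$ is at most $\mathcal R$. The triangle inequality and Lemma~\ref{lem:round}(a) give
\[
\tau_e(\eta)\le\frac t\eta\,\tau_e(t)\le\frac t\eta\,w_e\Big(\frac{\Lambda_i(e)}t+\mathcal R\Big)\le\frac{3w_e\Lambda_{i+1}(e)+12}\eta\le\sigma_e\eta^{-0.9}.
\]

The inequality can therefore fail only if $\mathcal R>\max\{2\Lambda_{i+1}(e),12r_e\}/t$ and~\eqref{eq:accepted} holds. The first of these conditions is determined before any test is run. When it holds, Lemmas~\ref{lem:round}(a) and~\ref{lem:test}(b) show that each test independently violates~\eqref{eq:accepted} with probability at least $3/32$, because $0.3\sqrt{12}>1$. So the probability of failure is at most $(29/32)^{t^3}\le e^{-t^2}\le e^{-\eta^2}$.
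\end{proof}

\begin{lemma}[Cost of the Scores]\label{lem:scoretime}
Apart from sorting, and apart from running $\Invert$ and its transpose, $\Scores(G)$ takes expected time $O(m)$.
\end{lemma}
\begin{proof}
The sets $Q_i$ are nested, so each $T_{Q_i}$ is built from the previous one. Building $H$, testing $S_i$ and computing $\Phi_i$ take expected time $O(mt_i^{-2})$. This includes checking $S_i$ against $\Phi_{i+1}$ by path maximum queries. Once all the forests are known, we check the edges of $D_{i-1}$ against $\Phi_i$ for $i=1,2,\dots$ in turn. This takes time $O(|Y_i|+i|D_{i-1}|)$ at level $i$. By Lemma~\ref{lem:reject}, the expected total is $O(m)$.
\end{proof}

\section{Running-Time Analysis}\label{sec:time}

We now close the induction and add up the costs.

\begin{lemma}[$\Invert$]\label{lem:invert}
Theorem~\ref{thm:scores} and the bound~\eqref{eq:invert} hold for every graph. On the input graph, one call to $\Scores$ followed by $\Solve_0$ or $\Route_0$ takes expected time $O(m)$.
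\end{lemma}
\begin{proof}
We use induction on $m$. The procedure $\Scores(G)$ calls $\Invert$ only on graphs with at most $m/t_1$ edges, and it makes no such call if $2m<t_1^8$. So Section~\ref{sec:scores} proves Theorem~\ref{thm:scores} for $G$. By Theorem~\ref{thm:conv}, each round of $\Invert$ on $G$ halves the mean squared error. This gives~\eqref{eq:invert} for $G$.

For the running time, let $m_*$ and $U$ be the size and the weight ratio of the original input. In passing from $G$ to $H$ or $H'$, the total resistance does not increase. The least resistance falls by a factor of at most $t_i$, while the number of edges falls by a factor of at least $t_i$. So every graph in the recursion has weight ratio at most $m_*^2U$. The exponents that we sort therefore lie in a range of size $m_*^{O(1)}$, and a radix sort of $k$ of them takes time $O(k+m_*^{0.1})$.

Put $\psi(m)=m+m_*^{0.1}m^{0.8}$, and consider one call to $\Scores$ followed by $\Solve_0$ or $\Route_0$ on a graph with $m$ edges. By Theorems~\ref{thm:scores} and~\ref{thm:tree} and Lemmas~\ref{lem:impl} and~\ref{lem:scoretime}, its expected time outside the recursive calls is at most $C_1\psi(m)$ for a constant $C_1$. We claim that its total expected time is at most $2C_1\psi(m)$.

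Level $i$ runs $O(t_i^3\log t_i)$ rounds of $\Invert$, together with their transposes, on graphs of expected size $O(mt_i^{-5})$. By induction and the concavity of $\psi$, these cost at most
\[
\sum_{i\ge1}O(t_i^3\log t_i)\cdot2C_1\cdot O(t_i^{-4})\,\psi(m)
\]
in expectation. The hidden constants depend on neither $t_0$ nor $C_1$. So the sum is at most $C_1\psi(m)$ when $t_0$ is large, which proves the claim. Finally, $\psi(m_*)=O(m_*)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The flow $R^{-1}Bx$ is feasible for the demand $Lx$, so $f$ is feasible for $\chi$. At termination, $\gap(f,x)\le\eps\zeta(x)\le\eps\,\OPT$. Both error bounds now follow from~\eqref{eq:gap}.

In one trial of the loop, Theorem~\ref{thm:conv} and Lemma~\ref{lem:invert} give
\[
\E\,\gap(f,x)=\E\|\Route_0(\chi-Lx)\|_R^2\le18\,\E\|x-L^{-1}\chi\|_L^2\le0.18\,\eps\,\OPT .
\]
So with probability at least $1/2$ the gap is at most $\eps\,\OPT/2$. In that case $\zeta(x)\ge\OPT-\gap(f,x)\ge\OPT/2$, and the loop ends. The trials are independent, and each takes expected time $O(m\log\eps^{-1})$ by Lemma~\ref{lem:invert}. Wald's identity completes the proof.
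\end{proof}

\section{Open Questions}

Our time bound holds in expectation. We do not know whether it can be made to hold with high probability, or deterministically. The solver of~\cite{KOSZ13} comes with a proof of numerical stability, and it would be good to have one here. Finally, we prove no lower bound on the dependence on $\eps$.

\end{document}
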